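\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\GC}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\DC}{\mathcal D}
\newcommand{\FC}{\mathcal F}
\newcommand{\OC}{\mathcal O}
\newcommand{\PC}{\mathcal P}
\newcommand{\QC}{\mathcal Q}
\newcommand{\TC}{\mathcal T}
\newcommand{\CB}{\mathbf C}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Character sums and random Fuchsian generation]{Character sums, representation varieties and random Fuchsian generation of finite classical groups}
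\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Liebeck and Shalev that a random homomorphism from an arbitrary Fuchsian group to a finite simple classical group of large rank is surjective. We also count these homomorphisms asymptotically over every finite field, and find the dimensions of the corresponding representation varieties in every characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we estimate the sum of an irreducible character of a finite classical group over the solutions of $x^m=1$, and apply the estimate to homomorphisms from Fuchsian groups. For classical groups of large rank, this removes the hypotheses on the Fuchsian group and on the field from the main results of Liebeck, Shalev and Tiep \cite{LST}, and from the counting formula of Larsen, Taylor and Tiep \cite{LTT}.

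Everitt \cite{Ev} proved Higman's conjecture that an oriented Fuchsian group maps onto almost all alternating groups. Liebeck and Shalev \cite{LS1} showed that in genus at least 2 (at least 3 in the non-oriented case), almost every homomorphism to a large finite simple group is onto. They conjectured \cite[p.~323]{LS1} that this holds for every Fuchsian group if the simple group is classical of sufficiently large rank.

The difficulty lies in the groups of small measure $\mu$, and above all in the triangle groups. Using the character bounds of \cite{BLST}, the paper \cite{LST} proves cases of the conjecture in which $\mu>2$, the rank is fixed, and $q\to\infty$ through prime powers congruent to 1 modulo the periods. Under similar hypotheses it estimates the number of homomorphisms to within a bounded power of $q$. An asymptotic formula for the number of homomorphisms to $GL_n(q)$ was found later in \cite{LTT}. It applies to oriented cocompact groups outside a list of 32 possible exceptions, with $q$ sufficiently large and prime to the periods. For representation varieties in characteristic zero, see also \cite{LL}.

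To state our results we fix some notation. As in \cite{LS1}, a \emph{Fuchsian group} $\G$ has generators $x_1,\dots,x_d$, $y_1,\dots,y_s$, together with either $a_1,b_1,\dots,a_g,b_g$ (the oriented case, $v=2$) or $a_1,\dots,a_g$ (the non-oriented case, $v=1$). The relations are $x_i^{m_i}=1$, where the periods $m_i$ are at least 2, and the \emph{long relation}
\[
x_1\cdots x_d\,y_1\cdots y_s\prod_{i=1}^g[a_i,b_i]=1,\quad\text{respectively}\quad
x_1\cdots x_d\,y_1\cdots y_s\prod_{i=1}^g a_i^2=1 .
\]
We put $e=vg+s$, and require that
\[
\mu=\mu(\G)=e-2+\sum_{i=1}^d\Big(1-\frac1{m_i}\Big)>0 .
\]
The cocompact groups are those with $s=0$.

Let $\Omega$ be one of $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$, $\Omega_n^{\pm}(q)$, or $\Omega_n(q)$ with $nq$ odd. Let $I$ be the corresponding group $GL$, $GU$, $Sp$ or $SO$, where $SO=\Omega$ for even $q$. A \emph{classical group of dimension $n$} will mean a group $G=\tilde G/Z_0$, where $\Omega\le\tilde G\le I$ and $Z_0\le\tilde G$ consists of scalars. We call it \emph{quasisimple} if $\tilde G=\Omega$. Every simple classical group of large rank is of this form. For a finite group $H$, let $j_m(H)$ be the number of solutions of $x^m=1$ in $H$.

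\begin{thm}\label{count}
For every Fuchsian group $\G$ there is $N(\G)$ such that the following hold for all $n\ge N(\G)$ and all prime powers $q$, with error terms satisfying $|\eta|\le q^{-\mu n/4}$.
\begin{itemize}
\item[(i)] If $G$ is a quasisimple classical group of dimension $n$ over $\F_q$, then
\[
|\Hom(\G,G)|=(1+\eta)\,|G|^{e-1}\prod_{i=1}^d j_{m_i}(G).
\]
\item[(ii)] If $\G$ is oriented and cocompact, then
\[
|\Hom(\G,GL_n(q))|=(1+\eta)\,(q-1)\,|GL_n(q)|^{2g-1}\,|\mathcal J_n(\F_q)|,
\]
where $\mathcal J_n=\{(t_1,\dots,t_d)\in GL_n^d: t_i^{m_i}=1 \text{ for all } i,\ \prod\det t_i=1\}$.
\end{itemize}
\end{thm}

Part (ii) is the formula of \cite{LTT}, now with no excluded groups and no condition on $q$. In particular $q$ may be 2, and the characteristic may divide the periods.

For an algebraic group $\GC$, write $J_m(\GC)=\{x\in\GC:x^m=1\}$.

\begin{cor}\label{dim}
Let $\G$ be a Fuchsian group, let $n$ be sufficiently large in terms of $\G$, and let $\KK$ be any algebraically closed field. For $\GC=SL_n(\KK)$, $Sp_n(\KK)$ or $SO_n(\KK)$,
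\[
\dim\Hom(\G,\GC)=(e-1)\dim\GC+\sum_{i=1}^d\dim J_{m_i}(\GC).
\]
If $\G$ is oriented and cocompact, then $\dim\Hom(\G,GL_n(\KK))=(2g-1)n^2+1+\dim\mathcal J_n(\KK)$.
\end{cor}

Next we turn to generation. Let $P_\G(G)$ be the proportion of epimorphisms in $\Hom(\G,G)$, and let $\ell(G)$ be the least index of a proper subgroup of $G$.

\begin{thm}\label{gen}
Let $\G$ be a Fuchsian group and let $\e>0$. There is $N(\G,\e)$ such that the following hold for all $n\ge N(\G,\e)$ and all $q$.
\begin{itemize}
\item[(i)] Every quasisimple classical group $G$ of dimension $n$ over $\F_q$ satisfies
\[
1-P_\G(G)\le \ell(G)^{-\mu+\e}.
\]
\item[(ii)] For $G=SL_n(q)$ we also have $1-P_\G(G)\ge\ell(G)^{-\mu-\e}$.
\end{itemize}
\end{thm}

Since $\ell(G)\to\infty$ as $|G|\to\infty$, part (i) proves the Liebeck--Shalev conjecture in full. Part (ii) shows that the exponent $\mu$ cannot be improved. The analogue of Higman's conjecture follows.

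\begin{cor}\label{quot}
Every Fuchsian group $\G$ maps onto every finite simple classical group of sufficiently large rank, by an epimorphism with torsion-free kernel.
\end{cor}

For the triangle group $(2,3,7)$, this says that all simple classical groups of large rank are Hurwitz groups. Many families were known to be Hurwitz by explicit constructions \cite{LT,LTW}. Unlike those papers and \cite{LST}, we give no numerical bound on the rank.

All these results rest on the following estimate. It is an averaged analogue of the Fomin--Lulov bound \cite{FL} for symmetric groups.

\begin{thm}\label{sums}
Let $m\ge2$ and $\e>0$. If $G$ is a classical group of dimension $n\ge N(m,\e)$ over any finite field, then for all $\chi\in\Irr(G)$,
\[
\Big|\sum_{x\in G,\ x^m=1}\chi(x)\Big|\le j_m(G)\,\chi(1)^{\frac1m+\e}.
\]
\end{thm}

The exponent $1/m$ appears in \cite{LST} for particular split semisimple elements of $GL_n(q)$, with a factor depending on $n$. For characters of small degree we deduce Theorem \ref{sums} from a bound of Guralnick, Larsen and Tiep \cite{GLT2}. For those of large degree we use Lusztig's classification, the Lusztig--Shoji theory of Green functions, and Geck's theorem that geometric conjugacy classes have uniform characteristic functions. Two further devices, restricting to a subgroup with few constituents and amplifying a character value by a tensor power, are adapted from \cite{GLT2}. Theorem \ref{gen} is proved by summing over maximal subgroups, as in \cite{LS1,LST}, and it depends on the classification of finite simple groups.

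\section{Character bounds}

This section contains the proof of Theorem \ref{sums}, and a fourth moment estimate needed in Section \ref{secgen}.

We write $X\lesssim Y$ if $X\le q^{o(n^2)}Y$. Here $o(n^2)$ may depend on fixed data such as $\G$ and $m$, but not on $q$ or on the elements and characters involved. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. Thus $n!\approx1$. All $O$ and $o$ terms are likewise uniform in $q$, and $n$ is always assumed large.

\subsection{Preliminaries}

Let $V$ be the natural module, over the field $\F=\F_q$ (or $\F_{q^2}$ in the unitary case) of characteristic $p$. Put $\kappa=1$ in the linear and unitary cases, and $\kappa=\frac12$ otherwise. In the linear case all subspaces count as totally singular, and $\perp$ means $\oplus$.

For a similarity $x$ of $V$, let $n_{\lambda,i}$ be the number of Jordan blocks of size at least $i$ with eigenvalue $\lambda\in\bar\F$. Then $c(x)=\sum n_{\lambda,i}^2$ is the dimension of the centralizer of $x$ in $GL_n$. The largest dimension $E(x)$ of an eigenspace satisfies $E(x)^2\le c(x)\le nE(x)$. We use the following standard facts.

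\begin{itemize}
\item[(P1)] The centralizer of $x$ in the algebraic group of similarities has dimension $\kappa c(x)+O(n)$ and has $2^{O(n)}$ components \cite[Theorems 3.1, 4.2]{LSe}. Hence $|G|\approx q^{\kappa n^2}$ and $|\CB_G(x)|\approx q^{\kappa c(x)}$.
\item[(P2)] Classical groups, similarity groups and their Levi subgroups have $q^{O(n)}$ conjugacy classes \cite{LP}.
\item[(P3)] Nonlinear irreducible characters of $G$ have degree at least $q^{n/3}$ \cite{LaS}. For $n\ge N(\e)$ we have $\sum_{\chi(1)>1}\chi(1)^{-\e}\le1$. For $\Omega$ this follows from \cite[Theorem 1.2]{LS2}, and it passes to $G$ because $|\tilde G:\Omega|\le q+1$.
\end{itemize}

\begin{thm}[{\cite[Theorem 1.3]{GLT2}}]\label{glt}
For every $\e>0$ there is $\delta>0$ such that $|\chi(h)|\le\chi(1)^\e$ whenever $G$ is a classical group, $\chi\in\Irr(G)$ and $|\CB_G(h)|\le|G|^\delta$.
\end{thm}

Suppose that $x^m=\zeta$ is a scalar, and write $m=p^am'$ with $p\nmid m'$. Then $V$ is a module for $R=\F[T]/(T^m-\zeta)$. The $m$ numbers $n_{\lambda,i}$ with $\lambda^m=\zeta$ and $i\le p^a$ have sum $n$. The least of them, $r(x)$, is the largest rank of a free summand of $V$. Therefore
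\begin{equation}\label{cx}
c(x)\ge \frac{n^2}m+\Big(\frac nm-r(x)\Big)^2 .
\end{equation}
On the other hand, take an element that permutes a basis of a totally singular subspace in an even number of $m$-cycles, acts dually on an opposite subspace if there is a form, and is trivial on a complement of bounded dimension. This gives
\begin{equation}\label{x0}
x_0\in\Omega,\qquad x_0^m=1,\qquad c(x_0)=n^2/m+O(1).
\end{equation}
By (P1) and (P2) it follows that
\begin{equation}\label{jm}
j_m(G)\approx|G|^{1-1/m},\qquad
\frac{\#\{x\in G: x^m=1,\ n-mr(x)\ge\delta n\}}{j_m(G)}\lesssim q^{-\delta^2n^2/2m^2}.
\end{equation}

\subsection{Characters of small degree}

\begin{lem}\label{restr}
Given $m$ and $\e>0$, there is $\delta>0$ such that the following hold for all classical groups $G$ of large dimension and all $\chi\in\Irr(G)$.
\begin{itemize}
\item[(i)] If $M\le G$ and $|G:M|\le q^{\delta n^2}$, then $\langle\chi,\chi\rangle_M\le\chi(1)^\e$.
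\item[(ii)] Let $V=V_0\perp V_1\perp\dots\perp V_m$, with $V_1,\dots,V_m$ isometric and $\dim V_0\le\delta n$. Let $H=\Omega(V_1)\times\dots\times\Omega(V_m)$. If $\chi(1)\le q^{\delta n^2}$, then $\langle\chi,\chi\rangle_H\le\chi(1)^\e$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $G=\tilde G$ and $\chi(1)>1$. By Theorem \ref{glt} and (P1), there is $\beta>0$ such that $|\chi(h)|\le\chi(1)^{\e/4}$ whenever $E(h)\le\beta n$. Take $\delta\le\beta/2$. If $h=(h_1,\dots,h_m)\in H$ has $E(h)>\beta n$, then $E(h_i)>\beta n/2m$ for some $i$. So by (P1) and (P2) there is $\gamma=\gamma(\beta,m)>0$ such that the elements with $E(h)>\beta n$ have density at most $q^{-\gamma n^2}$, both in $G$ and in $H$.

Take $\delta\le\min(1,\e)\gamma/3$. If $\chi(1)\le q^{\gamma n^2/3}$, then both inner products are at most $\chi(1)^{\e/2}+1\le\chi(1)^\e$. Otherwise $\langle\chi,\chi\rangle_M\le|G:M|\le\chi(1)^\e$.
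\end{proof}

\begin{lem}\label{decomp}
Let $x\in I$ with $x^m$ scalar. Then $V=V_0\perp V_1\perp\dots\perp V_m$, where $x$ fixes $V_0$, permutes $V_1,\dots,V_m$ cyclically, and $\dim V_0\le n-mr(x)+O(1)$.
\end{lem}

\begin{proof}
The linear case is clear, so let $f$ be the sesquilinear form on $V$. The condition that $Rv$ be totally singular amounts to at most $2m+1$ homogeneous quadratic equations over $\F_q$. By the Chevalley--Warning theorem, it has a nonzero solution in every subspace of dimension $h=4m+3$.

Suppose that $r(x)\ge(m+2)h$. In the $\F$-span of an $R$-basis of a free summand of rank $r(x)$, choose independent vectors $v_1,\dots,v_h$ one at a time, so that each $Rv_i$ is totally singular and orthogonal to its predecessors. Then $U=\sum Rv_i$ is totally singular and free of rank $h$. The module $V/U^\perp$ is dual to $U$, hence free, so $U^\perp$ has a free complement $U'$ of rank $h$.

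By the same argument there is $w\in U'$ with $Rw$ free and totally singular. As $U$ pairs perfectly with $U'$, there is $v\in U$ with $f(v,w)=1$ and $f(v,x^iw)=0$ for $0<i<m$. The $m$ subspaces $\langle x^iv,x^iw\rangle$ are mutually orthogonal hyperbolic planes, permuted cyclically by $x$. Their sum is free of rank 2. Pass to its orthogonal complement and repeat.
\end{proof}

\begin{prop}\label{small}
There is $\delta_0=\delta_0(m,\e)>0$ such that Theorem \ref{sums} holds for all $\chi$ with $\chi(1)\le q^{\delta_0n^2}$.
\end{prop}

\begin{proof}
Assume that $\chi(1)>1$. Take $\delta$ from Lemma \ref{restr} for $\e/2$, and let $\delta_0\le\delta$. Let $x\in\tilde G$ have $x^m$ scalar and $n-mr(x)\le\delta n/2$. Lemma \ref{decomp} gives a subgroup $H$ as in Lemma \ref{restr}(ii), whose factors are permuted cyclically by $x$.

Write $\chi|_H=\sum a_\lambda\lambda$. Only the $x$-stable $\lambda=\lambda_1\otimes\dots\otimes\lambda_m$ contribute to $\chi(x)$. An extension of such a $\lambda$ to $H\langle x\rangle$ permutes the $m$ tensor factors cyclically, and $x^m$ acts as a scalar. Its value at $x$ therefore has modulus $\lambda_1(1)=\lambda(1)^{1/m}$. Hence
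\[
|\chi(x)|\le\sum a_\lambda\lambda(1)^{1/m}\le\langle\chi,\chi\rangle_H\,\chi(1)^{1/m}\le\chi(1)^{1/m+\e/2}.
\]
By \eqref{jm}, if $\delta_0$ is small enough then the other solutions of $x^m=1$ form a proportion at most $1/\chi(1)$ of the whole. The sum is thus at most $j_m(G)(\chi(1)^{1/m+\e/2}+1)$ in modulus.
\end{proof}

\subsection{Uniform almost characters}

Let $\GC$ be $GL_n$, $CSp_n$, $SO_n$ ($n$ odd) or the connected similarity group $CSO_n$ ($n$ even). Choose the Frobenius endomorphism $F$ so that $I\le\GC^F$. The centre of $\GC$ is connected, and $|\GC^F:\Omega|=q^{O(1)}$.

Let $\TC$ be an $F$-stable maximal torus, of dimension $r$, with root system $\Phi$, Weyl group $W$ and dual torus $\TC^*$. For $w$ in the coset $WF$, let $T_w$ be the group of fixed points of $w$ on $\TC$. For a character $\phi$ of a reflection group, $b(\phi)$ is the least degree in which $\phi$ occurs in the symmetric algebra of the reflection representation. If $\phi$ is stable under a given coset, $\tilde\phi$ denotes a real extension to that coset, of finite order.

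Let $s\in\TC^*$ be fixed by some element of $WF$. Its stabilizer $W_s\le W$ is generated by the reflections with $\alpha^\vee(s)=1$, and its stabilizer $\mathcal W_s$ in $WF$ is a coset of $W_s$. For $w\in\mathcal W_s$, the element $s$ determines a character $\theta_{w,s}$ of $T_w$, and a Deligne--Lusztig character $R_w(\theta_{w,s})$. For $\mathcal W_s$-stable $\psi\in\Irr(W_s)$, put
\[
R_{s,\psi}=\frac1{|W_s|}\sum_{w\in\mathcal W_s}\tilde\psi(w)R_w(\theta_{w,s}).
\]
With $s$ taken up to conjugacy, these functions form an orthonormal basis of the space of \emph{uniform} functions.

We need the following parts of Lusztig's classification (\cite[Chapter 4]{Lu1}; see also \cite[Chapters 2, 4]{GM}). Each $\chi\in\Irr(\GC^F)$ belongs to a pair $(s,\FC)$, where $\FC\subseteq\Irr(W_s)$ is a family, and its uniform projection involves only the $R_{s,\psi}$ with $\psi\in\FC$. The minimum $b_\FC$ of $b(\psi\otimes\sgn)$ on $\FC$ is attained at a single character $\psi_0$. The degree polynomial of $\chi$ divides the order polynomial of $\GC^F$. It has degree $|\Phi^+|-b_\FC$ and leading coefficient $1/n_\chi$, where $1\le n_\chi\le2^n$.

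The order polynomial has $O(n\log n)$ cyclotomic factors, and the value of each at $q$ is within a factor 4 of its leading term. Hence
\begin{equation}\label{deg}
q^{2b_\FC}\approx|\GC^F|/\chi(1)^2 .
\end{equation}
The polynomial $R_{s,\psi}(1)$ has degree at most $|\Phi^+|-b(\psi\otimes\sgn)$. Compare leading terms in the polynomial identity $\chi(1)=\sum_\psi\langle\chi,R_{s,\psi}\rangle R_{s,\psi}(1)$. Since the special character $\psi_0\otimes\sgn$ occurs once in degree $b_\FC$, we recover the known formula
\begin{equation}\label{pos}
\pm R_{s,\psi_0}=\sum_{\chi\text{ belonging to }(s,\FC)}\frac{\chi}{n_\chi}.
\end{equation}

\begin{lem}\label{green}
Let $\CC$ be a connected reductive $F$-stable subgroup of $\GC$ containing $\TC$, with Weyl group $W_1$ and Green functions $Q_w$ $(w\in W_1F)$. For unipotent $u\in\CC^F$ we can write
\[
Q_w(u)=\frac1{|T_w|}\sum_{\phi}c_\phi\,\tilde\phi(w),\qquad |c_\phi|^2\le(q+1)^r|\CB_{\CC^F}(u)|,
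\]
where each $\phi\in\Irr(W_1)$ that occurs has the following properties:
\begin{itemize}
\item[(i)] $2b(\phi)\ge\dim\CB_\CC(u)-r$;
\item[(ii)] if $u^{p^a}=1$, then $\phi$ has no nonzero vector fixed by a parabolic subgroup of $W_1$ of type $A_{p^a}$.
\end{itemize}
\end{lem}

\begin{proof}
For $F$-stable $\phi$ put $Q_\phi=|W_1|^{-1}\sum_w\tilde\phi(w)Q_w$. Let $\OC_\phi$ be the unipotent class given by the Springer correspondence, in which the trivial character corresponds to the regular class. By theorems of Lusztig \cite[\S24]{Lu2} and Shoji \cite{Sh}, valid for all $p$ and $q$ (see \cite[Theorem 2.3]{G2}), $Q_\phi$ is supported on $\overline{\OC_\phi}$. Moreover the restrictions $Y_\phi$ of the $Q_\phi$ to the $\OC_\phi$ are linearly independent, and $Q_\phi-Y_\phi$ is a combination of the $Y_{\phi'}$ with $\OC_{\phi'}\subseteq\overline{\OC_\phi}\setminus\OC_\phi$.

So the span of the Green functions is the orthogonal sum, over the classes $\OC$, of the spaces $\langle Y_\phi:\OC_\phi=\OC\rangle$. Let $\delta_u$ be $|\CB_{\CC^F}(u)|$ times the characteristic function of the $\CC^F$-class of $u$. Its projection to that span is therefore $\sum c_\phi Q_\phi$, summed over $\phi$ with $\OC_\phi\subseteq\overline{u^\CC}$.

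Orthogonality of Green functions \cite[Theorem 6.9]{DL} gives $\langle Q_\phi,Q_w\rangle=\tilde\phi(w)/|T_w|$. This yields the formula for $Q_w(u)=\langle\delta_u,Q_w\rangle$. It also yields
\[
|\CB_{\CC^F}(u)|=\langle\delta_u,\delta_u\rangle\ge\frac1{|W_1|}\sum_w\frac{|\sum_\phi c_\phi\tilde\phi(w)|^2}{|T_w|}\ge(q+1)^{-r}\sum_\phi|c_\phi|^2 .
\]

For $u'\in\OC_\phi$, the $\phi$-isotypic part of the Springer sheaf has no cohomology below degree $\dim\CB_\CC(u')-r$. Its stalk at 1 begins in degree $2b(\phi)$. This gives (i).

For (ii), the Springer correspondence is independent of $F$, so we may take $F$ split. Suppose that $\phi$ has a vector fixed by the Weyl group of a Levi subgroup $L$ of type $A_{p^a}$, and let $LU$ be a corresponding parabolic subgroup. Let $l\in L^F$ be regular unipotent. Green functions of $L$ take the value 1 at $l$. By the Mackey formula, the average of $Q_\phi$ over $lU^F$ is therefore the dimension of the space of fixed vectors, which is nonzero. So $lU$ meets $\overline{u^\CC}$, whence $l^{p^a}=1$. But $l$ has order $p^{a+1}$.
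\end{proof}

Let $\Sigma$ be the set of nonzero weights of $\TC$ on $V$. In the symplectic and orthogonal cases $\Sigma$ has an involution $a\mapsto a^*$, and partitions of $\Sigma$ are required to be stable under it. For a partition $\PC$ of $\Sigma$, consider the reflections in the roots $a-b$, where $a,b$ lie in one block and $b\ne a,a^*$. Let $\nu(\PC)$ be their number and $W(\PC)$ the group they generate. Then
\begin{equation}\label{nu}
2\nu(\PC)=\kappa n^2\|\PC\|^2+O(n),\qquad\text{where }\ \|\PC\|^2=\sum_{B\in\PC}(|B|/n)^2 .
\end{equation}
We write $\PC\wedge\QC$ for the common refinement of two partitions. For $t\in\TC$, let $W_t$ be the Weyl group of $\CB_\GC(t)^\circ$.

\begin{lem}\label{young}
Let $W_1$ be a reflection subgroup of $W$ and let $\phi\in\Irr(W_1)$. There is a partition $\PC$ such that $W(\PC)\le W_1$, the restriction of $\phi$ to $W(\PC)$ contains $\sgn$, and $\nu(\PC)\ge b(\phi)-n$.

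Suppose further that $W_1=W_t$, that $t$ has at most $m'$ eigenvalues, and that $\phi$ has no vector fixed by a parabolic subgroup of type $A_h$. Then $\PC$ can be taken to have at most $m'h$ blocks.
\end{lem}

\begin{proof}
The group $W_1$ is a product of factors $S_k$, $W(B_k)$ and $W(D_k)$, which we treat separately. In $W_t$ there is one factor for each eigenvalue or dual pair of eigenvalues.

If $\phi$ is the character of $S_k$ labelled by $\alpha$, take one block for each column of $\alpha$, together with the dual blocks if there is an involution. These contribute $\sum_i\binom{\alpha_i'}2=b(\phi)$ reflections. If $\phi$ has no $S_{h+1}$-fixed vector, then $\alpha_1\le h$.

Now let $\phi$ be the character of $W(B_k)$ labelled by $(\alpha,\beta)$, or a constituent of its restriction to $W(D_k)$. For each column of $\alpha$ or $\beta$, of length $l$ say, take a self-dual block of size $2l$. Then $\phi$ contains $\sgn$ on $\prod W(D_l)$. This group has $\sum l(l-1)$ reflections, and $b(\phi)\le\sum l(l-1)+k$. The restriction of $(\alpha,\beta)$ to $S_k$ contains the character $\alpha+\beta$, so the hypothesis on fixed vectors gives $\alpha_1+\beta_1\le h$.

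When $(\alpha,\alpha)$ splits on $W(D_k)$, a sign change interchanges its two constituents. This sign change normalizes $\prod W(D_l)$ and permutes the parabolic subgroups of type $A_h$, so the same conclusions hold.
\end{proof}

\begin{prop}\label{almost}
Let $\chi\in\Irr(\GC^F)$ belong to $(s,\FC)$, let $\psi\in\FC$ be $\mathcal W_s$-stable, and let $x\in\GC^F$. There are partitions $\PC,\QC$ of $\Sigma$ such that
\[
|R_{s,\psi}(x)|^2\lesssim|\CB_{\GC^F}(x)|\,|\GC^F|^{-\|\PC\wedge\QC\|^2},
\]
\[
|\GC^F|^{\|\PC\|^2}\gtrsim|\CB_{\GC^F}(x)|,\qquad |\GC^F|^{\|\QC\|^2}\gtrsim|\GC^F|/\chi(1)^2 .
\]
If $x^m$ is scalar, then $\PC$ can be taken to have at most $m$ blocks.
\end{prop}

\begin{proof}
Let $x=tu$ be the Jordan decomposition, let $\CC=\CB_\GC(t)^\circ$, and choose $\TC$ inside $\CC$. The character formula \cite[Theorem 4.2]{DL} gives
\[
R_{s,\psi}(x)=\frac1{|W_t||W_s|}\sum_{v\in W}\ \sum_{w\in W_tF\cap\mathcal W_{vs}}\tilde\psi(v^{-1}wv)\,Q_w(u)\,\theta_{w,vs}(t).
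\]
As $|W|\approx1$, it is enough to treat one $v$. Replacing $(s,\psi)$ by a conjugate, we take $v=1$. Let $W'$ be generated by the reflections $s_\alpha$ with $\alpha(t)=\alpha^\vee(s)=1$. Then $W_tF\cap\mathcal W_s$ is a union of cosets $W'w_0$, where each $w_0$ normalizes $W'$.

We claim that $\theta_{w,s}(t)$ is constant on each of these cosets. Let $X,Y$ be the character and cocharacter lattices of $\TC$, and represent $s,t$ by $\dot s\in X\otimes\mathbb Q$, $\dot t\in Y\otimes\mathbb Q$. With the usual identifications \cite[\S5]{DL}, $\theta_{w,s}(t)=\exp\big(2\pi i\langle\dot s,(w-1)\dot t\rangle\big)$. Replacing $w$ by $s_\alpha w$ changes the pairing by $\langle\alpha,w\dot t\rangle\langle\dot s,\alpha^\vee\rangle$, which is an integer. This proves the claim.

By Lemma \ref{green}, it remains to bound
\[
\Theta=\frac1{|W'|}\sum_{w\in W'w_0}\frac{\tilde\phi(w)\tilde\psi(w)}{|T_w|}
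\]
for each $\phi$ occurring in that lemma. Let $S^i$ be the $i$th symmetric power of $Y\otimes\mathbb R$. The map $\bar w=w/q$ has finite order, and $1/|T_w|=q^{-r}\sum_iq^{-i}\,\mathrm{tr}(\bar w,S^i)$. Hence
\begin{equation}\label{molien}
|\Theta|\le\sum_{i\ge0}q^{-i}\dim(\phi\otimes\psi\otimes S^i)^{W'}.
\end{equation}

Apply Lemma \ref{young} to $\phi$ and to $\psi\otimes\sgn$, obtaining $\PC$ and $\QC$. The two lower bounds in the statement follow from \eqref{nu}, Lemma \ref{green}(i) and \eqref{deg}. If $x^m$ is scalar, then $t$ has at most $m'$ eigenvalues and $u^{p^a}=1$, so $\PC$ has at most $m'p^a=m$ blocks.

Conjugate $\PC$ under $W_t$ and $\QC$ under $W_s$ so that $b=\nu(\PC\wedge\QC)$ is as small as possible. Now $\phi$ lies in $\Ind_{W(\PC)}^{W_t}\sgn$, and $\psi$ lies in $\Ind_{W(\QC)}^{W_s}1$. Suppose that the $i$th term of \eqref{molien} is nonzero. By Mackey's formula, $S^i$ contains $\sgn$ on $W'\cap W(\PC')\cap W(\QC')$ for some such conjugates $\PC',\QC'$. This group contains $W(\PC'\wedge\QC')$. A polynomial negated by $b$ distinct reflections is divisible by $b$ distinct linear forms, so $i\ge b$.

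Finally, $\dim S^{b+i}\le\dim S^b\dim S^i$ and $b\le n^2$. Therefore
\[
|\Theta|\le|W|\,q^{-b}(b+1)^r(1-q^{-1})^{-r}\lesssim q^{-b}.
\]
With \eqref{nu} and the bound on $c_\phi$, this completes the proof.
\end{proof}

\begin{cor}\label{large}
\begin{itemize}
\item[(i)] Let $Z_0\le\GC^F$ be a group of scalars, and let $X=\{x\in\GC^F:x^m\in Z_0\}$. Let $M\le\GC^F$ and $\psi\in\Irr(M)$. Suppose that $\Ind_M^{\GC^F}\psi$ has $\nu$ irreducible constituents, counted with multiplicity, so that $\nu\le|\GC^F:M|$. Then
\[
\Big|\sum_{x\in X\cap M}\psi(x)\Big|\lesssim\nu\,|M|^{1-1/m}\psi(1)^{1/m}.
\]
\item[(ii)] If $\chi\in\Irr(\GC^F)$ and $\chi(1)=|\GC^F|^{\sigma-\sigma^2/2}$ with $0\le\sigma\le1$, then
\[
\frac1{|\GC^F|}\sum_{x\in\GC^F}|\chi(x)|^4\lesssim|\GC^F|^{2\sigma^2}.
\]
\end{itemize}
\end{cor}

\begin{proof}
Write $H=\GC^F$.

(i) By Geck's theorem \cite[Theorem 2.14]{G1}, the set of rational points of an $F$-stable conjugacy class of $\GC$ has uniform characteristic function. Hence so does $X$. In summing $\chi\in\Irr(H)$ over $X$, we may therefore replace $\chi$ by its uniform projection. This is a combination of at most $|W|$ of the functions in Proposition \ref{almost}, with coefficients of modulus at most 1.

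If $\PC$ has at most $m$ blocks, then $\|\PC\wedge\QC\|^2\ge\|\QC\|^2/m$ by the Cauchy--Schwarz inequality. So the class of $x\in X$ contributes
\[
\lesssim|H|\,|\CB_H(x)|^{-1/2}\big(\chi(1)^2/|H|\big)^{1/2m}\lesssim|H|^{1-1/m}\chi(1)^{1/m},
\]
by \eqref{cx}. With (P2), this proves the case $M=H$. The general case follows from the identity $|H:M|\sum_{X\cap M}\psi=\sum_X\Ind_M^H\psi$.

(ii) We first show that
\begin{equation}\label{meet}
\|\PC\wedge\QC\|\ge\|\PC\|+\|\QC\|-1 .
\end{equation}
Let $z_{ij}=|B_i\cap B_j'|/n$, where the $B_i$ and $B'_j$ are the blocks of $\PC$ and $\QC$. Let $(u_i)$ and $(v_j)$ be the unit vectors proportional to $(|B_i|)$ and $(|B'_j|)$. Since $u_i+v_j\le1+u_iv_j$,
\[
\|\PC\|+\|\QC\|=\sum z_{ij}(u_i+v_j)\le1+\sum z_{ij}u_iv_j\le1+\|\PC\wedge\QC\|.
\]

Let $R=R_{s,\psi_0}$, and write $|\CB_H(x)|=|H|^{\alpha^2}$ with $\alpha\ge0$. In Proposition \ref{almost} we have $\|\PC\|\ge\alpha-o(1)$ and $\|\QC\|\ge1-\sigma-o(1)$. By \eqref{meet},
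\[
|R(x)|^4/|\CB_H(x)|\lesssim|H|^{\alpha^2-2\max(0,\alpha-\sigma)^2}\le|H|^{2\sigma^2}.
\]
Summing over classes gives $\langle R^2,R^2\rangle\lesssim|H|^{2\sigma^2}$. Products of characters have nonnegative inner products, so \eqref{pos} gives $\langle\chi^2,\chi^2\rangle\le n_\chi^4\langle R^2,R^2\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{sums}}

By Proposition \ref{small} we may assume that $\chi(1)>q^{\delta_0n^2}$. Corollary \ref{large}(i) with $M=\tilde G$, together with \eqref{jm}, bounds the sum by $q^{o(n^2)}j_m(G)\chi(1)^{1/m}$. For large $n$ the first factor is at most $\chi(1)^\e$. \qed

\section{Fuchsian groups and representation varieties}

Here we prove Theorem \ref{count} and deduce Corollary \ref{dim}. We use the classical Frobenius formula in the following form (see \cite[3.2]{LS1}).

\begin{lem}\label{frob}
Let $f_1,\dots,f_d$ be class functions on a finite group $H$. The sum of $\prod f_i(x_i)$ over all solutions in $H$ of the long relation equals
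\[
|H|^{e-1}\sum_{\psi\in\Irr(H)}\iota_\psi\,\psi(1)^{2-e-d}\prod_{i=1}^d\sum_{x\in H}f_i(x)\psi(x).
\]
If $s=0$, then $\iota_\psi$ is $1$ in the oriented case, and is the $g$th power of the Frobenius--Schur indicator otherwise. If $s>0$, then $\iota_\psi$ is $1$ for trivial $\psi$ and $0$ for all other $\psi$.
\end{lem}

When $f_i$ is the characteristic function of $\{x:x^{m_i}=1\}$, this sum is $|\Hom(\G,H)|$. Note that $2-e-d+\sum1/m_i=-\mu$.

\subsection{Proof of Theorem \ref{count}}

Let $G$ be any classical group, and put $\Pi=|G|^{e-1}\prod j_{m_i}(G)$. By Theorem \ref{sums} and (P3), with $\e$ small, the total contribution of the nonlinear characters to $|\Hom(\G,G)|$ has modulus at most
\begin{equation}\label{err}
\Pi\sum_{\chi(1)>1}\chi(1)^{-\mu+d\e}\le\Pi\,q^{-2\mu n/7}.
\end{equation}
The trivial character contributes $\Pi$. This proves (i).

In (ii), the linear characters contribute $(q-1)|G|^{2g-1}|\mathcal J_n(\F_q)|$, and $|\mathcal J_n(\F_q)|\ge\prod j_{m_i}(SL_n(q))$. So it suffices to show that $j_m(GL_n(q))\le q^{o(n)}j_m(SL_n(q))$.

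The algebra $\F_q[T]/(T^m-1)$ has at most $m$ indecomposable modules. Hence the solutions of $x^m=1$ form at most $(n+1)^m$ classes, and each has centralizer of order at least $4^{-m}q^{c(x)}\ge4^{-m}q^{n^2/m}$. The element \eqref{x0} lies in $SL_n(q)$ and has centralizer of order at most $q^{n^2/m+O(1)}$. The required inequality follows. \qed

\medskip
For later use, note that part (i) and \eqref{jm} give
\begin{equation}\label{size}
|\Hom(\G,G)|\approx|G|^{1+\mu}\qquad(G\text{ quasisimple}).
\end{equation}

\subsection{Deduction of Corollary \ref{dim}}

The varieties concerned are defined over $\mathbb Z$, and their dimensions in characteristic zero agree with those in almost all characteristics. So we may take $\KK=\bar\F_p$. For $p=2$ and $n$ odd there is a bijective morphism of groups $SO_n\to Sp_{n-1}$, and we may omit this case.

Fix $n$, and choose $q_0$ so that all irreducible components of these varieties are defined over $\F_{q_0}$. Let $q$ run through the even powers of $q_0$. By the Lang--Weil estimate \cite{LW}, each variety of dimension $f$ has a number of $\F_q$-points lying between two positive multiples of $q^f$. Theorem \ref{count} now gives the result for $SL_n$, $Sp_n$ and $GL_n$.

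The group $SO_n(q)$ has at most two linear characters, so \eqref{err} gives the upper bound on the dimension. The variety $J_m(\GC)$ is a finite union of classes. Enlarging $q_0$, we may assume that each meets $SO_n(q_0)$, which lies in $\Omega_n(q)$. Then $j_m(\Omega_n(q))$ is at least a positive multiple of $q^{\dim J_m(\GC)}$, and Theorem \ref{count}(i) for $\Omega_n(q)$ gives the lower bound. \qed

\section{Probabilistic generation of classical groups}\label{secgen}

We come now to Theorem \ref{gen}. Throughout this section $G$ is quasisimple. For $M\le G$ put
\[
\pi(M)=|G:M|\,\frac{|\Hom(\G,M)|}{|\Hom(\G,G)|}.
\]
This is the expected number of points of $G/M$ fixed by the image of a random homomorphism. It bounds the probability that the image lies in a conjugate of $M$.

\subsection{Subgroups of small index}

\begin{prop}\label{index}
For every $\e>0$ there is $\delta>0$ such that, for large $n$, every proper subgroup $M$ of index at most $q^{\delta n^2}$ satisfies $\pi(M)\le|G:M|^{-\mu+\e}$.
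\end{prop}

\begin{proof}
Fix a small $\e_1>0$, and take $\delta$ from Lemma \ref{restr} for $\e_1$. For $\psi\in\Irr(M)$, let $D_\psi=|G:M|\psi(1)$, and let $\nu_\psi$ be the number of irreducible constituents of $\Ind_M^G\psi$, counted with multiplicity. By Frobenius reciprocity, Lemma \ref{restr}(i) and (P3),
\begin{equation}\label{few}
\sum_{D_\psi\le D}\nu_\psi\le\sum_{\chi(1)\le D}\langle\chi,\chi\rangle_M\le2D^{2\e_1}\qquad(D\ge1).
\end{equation}
Applying Theorem \ref{sums} to the constituents of $\Ind_M^G\psi$, we get
\[
|G:M|\,\Big|\sum_{x\in M,\ x^m=1}\psi(x)\Big|\le2j_m(G)D_\psi^{1/m+3\e_1}.
\]
Expand $|\Hom(\G,M)|$ by Lemma \ref{frob}, and use Theorem \ref{count}(i) for the denominator of $\pi(M)$. The term of $\psi$ in $\pi(M)$ is then $O(D_\psi^{-\mu+3d\e_1})$. Summing dyadically with \eqref{few}, the terms with $D_\psi\ge D$ have total modulus
\begin{equation}\label{tail}
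O\big(D^{-\mu+(3d+2)\e_1}\big).
\end{equation}
Take $D=|G:M|$, which exceeds $q^{n/3}$.
\end{proof}

\subsection{Parabolic subgroups}

\begin{prop}\label{parab}
Let $U$ be a proper nonzero totally singular subspace of $V$, and let $P$ be its stabilizer in $\GC^F/Z(\GC^F)$. The number of homomorphisms $\G\to P$ whose image is irreducible on $U$ is $\lesssim|P|^{1+\mu}$.
\end{prop}

\begin{proof}
Write $P=QL$, with $Q$ the unipotent radical. For $\psi\in\Irr(L)$, the Harish-Chandra induction of $\psi$ has at most $|W|$ constituents \cite[Chapter 10]{Ca}. So by Corollary \ref{large}(i),
\begin{equation}\label{psum}
\Big|\sum_{x\in P,\ x^m=1}\psi(x)\Big|\lesssim|P|^{1-1/m}\psi(1)^{1/m}.
\end{equation}
If $s>0$, the result follows from the case $\psi=1$. So assume that $s=0$.

We use a weighted form of Weil's cocycle count \cite{We}. Let $K$ be an abelian normal subgroup of a finite group $H$. Let $f_i\ge0$ be class functions on $H$, and let $\bar f_i$ be the class functions on $H/K$ obtained by summing over cosets. Fix a solution of the long relation in $H/K$, with entries $\bar x_i,\bar a_i$ (and $\bar b_i$). Let $\Lambda$ be the set of characters of $K$ fixed by all these entries, except that in the non-oriented case they are to be inverted by the $\bar a_i$. We claim that the sum of $\prod f_i(x_i)$ over the solutions in $H$ lifting the given one is at most
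\begin{equation}\label{layer}
|\Lambda|\,|K|^{e-1}\prod\bar f_i(\bar x_i).
\end{equation}

Indeed, this sum is $|K|^{-1}\sum_{\lambda\in\Irr(K)}\sum\lambda(\rho)\prod f_i(x_i)$, where the inner sum is over all lifts of the entries and $\rho\in K$ is the value of the long relator. Suppose that the inner sum is nonzero. Work through the factors of the relator from left to right, so that at each stage $\lambda$ is known to be fixed by the product of the earlier factors. The substitution $x_i\mapsto kx_ik^{-1}$, for $k\in K$, multiplies the inner sum by $\lambda(k)/\lambda(x_ikx_i^{-1})$. So $x_i$ fixes $\lambda$. In the same way, the substitutions $a\mapsto ka$ and $b\mapsto kb$ in a factor $aba^{-1}b^{-1}$ show that $aba^{-1}$ and $ab$ fix $\lambda$, and hence $a$ and $b$ do. The substitution $a\mapsto ka$ in a factor $a^2$ shows that $a$ inverts $\lambda$. Thus $\lambda\in\Lambda$, and \eqref{layer} follows.

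In the linear case $Q\cong\Hom(V/U,U)$. Otherwise $Q$ has two abelian layers: $\Hom(U^\perp/U,U)$, and the symmetric, alternating or Hermitian tensors on $U$. Suppose that the image of $\G$ in $L$ is irreducible on $U$, and fix $0\ne u_0\in U$. As a $\G$-module, the layer of homomorphisms is generated by the maps with image in $\langle u_0\rangle$. The layer of tensors is generated by the symmetrizations (of the appropriate kind) of the $u_0\otimes u$ with $u\in U$, together with the diagonal tensors for a basis of $U$ in the symplectic case.

So each layer is generated as a module by a subgroup of order $q^{O(n)}$. A character in $\Lambda$ is determined by its restriction to this subgroup, whence $|\Lambda|\le q^{O(n)}$. Apply \eqref{layer} to each layer, and then apply Lemma \ref{frob} to $L$. The number of homomorphisms in question is at most
\[
q^{O(n)}|P|^{e-1}\sum_{\psi\in\Irr(L)}\psi(1)^{2-e-d}\prod_{i=1}^d\Big|\sum_{x\in P,\ x^{m_i}=1}\psi(x)\Big| .
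\]
By \eqref{psum} and (P2), this is $\lesssim|P|^{1+\mu}$.
\end{proof}

\subsection{Classical subgroups and their extensions}

In this subsection $\Delta$ is the full projective similarity group of a classical space of dimension $k\le n$ over a field of size $q^{O(1)}$. The error factors of Section 2 for this space are still $q^{o(n^2)}$. If $k$ is bounded then $|\Delta|\approx1$, so we may assume that $k$ is large.

\begin{prop}\label{inner}
For $\psi\in\Irr(\Delta)$ we have $\big|\sum_{x^m=1}\psi(x)\big|\lesssim|\Delta|^{1-1/m}\psi(1)^{1/m}$. Consequently $|\Hom(\G,\Delta)|\lesssim|\Delta|^{1+\mu}$.
\end{prop}

\begin{proof}
The second assertion follows from the first by Lemma \ref{frob} and (P2). The first is Corollary \ref{large}(i), unless the space $V'$ is orthogonal of even dimension. In that case the corollary bounds the sum over the subgroup of proper elements, which has index 2. It remains to treat the improper elements, and these occur only for even $m$.

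Let $V''$ be a hyperbolic plane. Let $M\le CSO(V'\perp V'')$ be the group of pairs $(x,y)$ of similarities with the same multiplier $\lambda$ that are both proper or both improper. It has index $q^{O(k)}$ and projects onto the similarity group of $V'$.

If $y$ is improper, then $y^2=\lambda$. If $x$ is improper, then it has $\sqrt\lambda$ as an eigenvalue, so $x^m$ is scalar only when $x^m=\lambda^{m/2}$. Thus for an improper pair, $(x,y)^m$ is scalar if and only if $x^m$ is. Now apply Corollary \ref{large}(i) to the inflation of $\psi$ to $M$, and to its product with the character that is $-1$ on improper pairs, and subtract.
\end{proof}

Write $\Delta=\DC^F$, where $\DC$ is the algebraic group of projective similarities. We next consider groups $A$ of automorphisms of $\Delta$ that contain $\Delta$ with fixed prime index $t$, and are of one of the following two kinds.
\begin{itemize}
\item[(F)] $A=\langle\Delta,F_0\rangle$, where $F_0$ is a Frobenius endomorphism of $\DC$ commuting with $F$, and $F_0^t\in\Delta F$.
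\item[(G)] $\Delta$ is linear or unitary, $t=2$, and $A$ is generated by $\Delta$ and the inverse transpose map.
\end{itemize}
Elements of $A\setminus\Delta$ will be called \emph{outer}.

\begin{lem}\label{outer}
Let $z\in A$ be outer, with $z^m=1$.
\begin{itemize}
\item[(i)] $|\CB_A(z)|\gtrsim|A|^{1/m}$.
\item[(ii)] If $m=2$, then $|z^A|\,|\psi(z)|\lesssim(|A|\psi(1))^{1/2}$ for all $\psi\in\Irr(A)$.
\end{itemize}
\end{lem}

\begin{proof}
In case (G) we work in the extension of $GL_k$ or $GU_k$ by the inverse transpose map, where $z^m$ is a scalar. This changes group orders only by a factor $q^{O(1)}$.

We first reduce (ii) to a count. We have
\[
\frac{|z^A|^2|\psi(z)|^2}{\psi(1)}=\sum_{x,x'\in z^A}\psi(xx'^{-1}).
\]
Here $x^2=x'^2$ is central, so $x$ inverts $y=xx'^{-1}$. Given one pair $(x,x')$ with quotient $y$, any other has first entry $ax$, where
\begin{equation}\label{cocycle}
a\text{ is not outer},\qquad ay=ya,\qquad a\cdot xax^{-1}=1.
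\end{equation}
It suffices to show that \eqref{cocycle} has $\lesssim|\CB_A(y)|^{1/2}$ solutions. For $|\psi(y)|\le|\CB_A(y)|^{1/2}$, and so the sum above is then $\lesssim\sum_y|\CB_A(y)|\lesssim|A|$.

\emph{Case} (F). Replacing $z$ by another generator of $\langle z\rangle$, we may assume that $z\in\Delta F_0$. Then $z$ is induced by a Frobenius endomorphism $F_z$ of $\DC$, with $F_z^t=z^tF$. Hence $\CB_\Delta(z)=\CB_\DC(z^t)^{F_z}$, which has order $\approx|\CB_\Delta(z^t)|^{1/t}$. As $z^t$ has order dividing $m/t$, part (i) follows from (P1) and \eqref{cx}.

For \eqref{cocycle}, the group $\CC=\CB_\DC(y)$ has $2^{O(k)}$ components. Suppose that a component contains a solution $a_0$, and put $F'=a_0F_x$, so that $F'^2=F$. By Lang's theorem, the solutions in this component are the elements $b^{-1}F'(b)a_0$ with $b\in(\CC^\circ)^F$. Their number is $|(\CC^\circ)^F:(\CC^\circ)^{F'}|\approx|\CB_A(y)|^{1/2}$.

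\emph{Case} (G). For (i) put $x=z$ and $y=z^2$. For (ii) let $x,y$ be as in \eqref{cocycle}. In both cases $x$ acts on $GL_k(\bar\F)$ by $a\mapsto(a^*)^{-1}$, where $*$ is the adjoint for a nondegenerate bilinear form $B$. We have $y^*=y^{\pm1}$. Also $B(u,v)=B(v,hu)$, where $h$ is a scalar multiple of $x^{\pm2}$, and hence of a power of $y$. So $*$ is an involution of the algebra $\mathcal E$ of matrices commuting with $y$. Let $\mathcal E^+$ be its fixed space. We claim that
\begin{equation}\label{half}
\dim\mathcal E^+\le(\dim\mathcal E+k)/2 .
\end{equation}

The map $a\mapsto B_a$, where $B_a(u,v)=B(u,av)$, identifies $\mathcal E$ with the space of bilinear forms $B'$ satisfying $B'(yu,v)=B'(u,y^*v)$. Write $\bar\F^k$ as a direct sum of cyclic $\langle y\rangle$-modules $V_i$. Then $\mathcal E=\bigoplus\mathcal E_{ij}$, where $\mathcal E_{ij}$ consists of the forms supported on $V_i\times V_j$, and $\dim\mathcal E_{ii}\le\dim V_i$. Since $B_{a^*}(u,v)=B_a(v,hu)$, the involution interchanges $\mathcal E_{ij}$ and $\mathcal E_{ji}$. This proves \eqref{half}.

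The group $\mathcal E^\times$ acts on $\mathcal E^+$ by $b\cdot a=bab^*$. In (i), the stabilizer of 1 is the centralizer of $z$. Its dimension is at least $(c(y)-k)/2\ge k^2/m-k/2$, as required.

In (ii), the solutions of \eqref{cocycle} are the $F$-fixed points of $Y=\mathcal E^+\cap\mathcal E^\times$. Let $J$ be the radical of $\mathcal E$. The fibres of $Y\to(\mathcal E/J)^\times$ are affine spaces of dimension $f=\dim(J\cap\mathcal E^+)$. If $F$ defines an $\F_{q_1}$-structure, then each $F$-stable fibre has $q_1^f$ fixed points.

The image of $Y$ has dimension $\dim\mathcal E^+-f$, and is a union of orbits of $(\mathcal E/J)^\times$ on symmetric units. Now $\mathcal E/J$ is a product of matrix algebras whose degrees have sum at most $k$. By the classification of symmetric and skew-symmetric forms, there are at most $2^k$ such orbits, and their stabilizers have at most $2^k$ components. By Lang's theorem, the image has at most $q_1^{\dim\mathcal E^+-f+O(k)}$ fixed points. So $|Y^F|\lesssim q_1^{\dim\mathcal E^+}$, and \eqref{half} gives the required bound.
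\end{proof}

The next bound is weaker than that of Proposition \ref{inner}. It is sufficient because $|A|^t\approx|G|$ in the application.

\begin{prop}\label{twist}
There is $c=c(\G,t)>0$ such that $|\Hom(\G,A)|\lesssim|A|^{1+t\mu-c}$.
\end{prop}

\begin{proof}
Let $\psi\in\Irr(A)$, and write $\psi(1)=|A|^\xi$, where $\xi=\sigma-\sigma^2/2$ and $0\le\sigma\le1$. The restriction of $\psi$ to $(\DC^\circ)^F$ has at most $2t$ constituents, all of the same degree, and restriction can only increase $\langle\psi^2,\psi^2\rangle$. So Corollary \ref{large}(ii) gives $\langle\psi^2,\psi^2\rangle_A\lesssim|A|^{2\sigma^2}$. We thus have three bounds for $z\in A$:
\[
|\psi(z)|\le\psi(1),\qquad|\psi(z)|\lesssim|\CB_A(z)|^{1/4}|A|^{\sigma^2/2},\qquad|\psi(z)|\le|\CB_A(z)|^{1/2}.
\]
Combining them with Lemma \ref{outer}(i) and (P2), we obtain
\begin{equation}\label{loss}
\sum_{z\text{ outer},\ z^m=1}|\psi(z)|\lesssim|A|^{1-1/m+L_m}\,\psi(1)^{1/m},
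\end{equation}
where $L_m$ is the least of the three numbers
\[
L^{(1)}=\Big(1-\frac1m\Big)\xi,\qquad L^{(2)}=\frac{\sigma^2}2+\frac{1/4-\xi}m,\qquad L^{(3)}=\frac{1/2-\xi}m .
\]
For $m=2$, Lemma \ref{outer}(ii) allows us to take $L_2=0$ instead.

Table \ref{tab} gives upper bounds for $L_m$, valid for all $\sigma\in[0,1]$. To check a row, subtract the stated bound from each $L^{(i)}$. The three differences are respectively increasing, convex and decreasing in $\sigma$. Use them on $[0,\sigma_1]$, $[\sigma_1,\sigma_2]$ and $[\sigma_2,1]$. It is then enough to check $L^{(1)},L^{(2)}$ at $\sigma_1$ and $L^{(2)},L^{(3)}$ at $\sigma_2$. The last two columns give the larger value in each of these pairs, rounded up.

\begin{table}[ht]
\caption{Bounds for $L_m$}\label{tab}
\[
\begin{array}{c|c|cc|cc}
\hline
m&L_m\le&\sigma_1&\sigma_2&\text{at }\sigma_1&\text{at }\sigma_2\\ \hline
4&0.047(1+\xi)&1/15&1/3&0.0487&0.0556\\
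6&0.036(1+\xi)&0.04&0.28&0.0360&0.0432\\
\ge8&0.036(1+\xi)&0&0.28&0.0313&0.0404\\ \hline
3&1/16&0.09&0.4&0.0588&0.0600\\
\ge5&1/16&0&0.28&0.0500&0.0519\\
9&1/24&0&0.28&0.0278&0.0403\\ \hline
\end{array}
\]
\end{table}

Sort the homomorphisms by the set $O$ of indices $i$ for which the image of $x_i$ is outer. Then $t\mid m_i$ for $i\in O$. Apply Lemma \ref{frob}, using Proposition \ref{inner} for $i\notin O$ and \eqref{loss} for $i\in O$. The term of $\psi$ is $\lesssim|A|^{1+(1-\xi)\mu+\sum_OL_{m_i}}$. By (P2) and compactness, it suffices to prove, for each $O$ that occurs, that
\begin{equation}\label{need}
\sum_{i\in O}L_{m_i}<(t-1+\xi)\mu\qquad(0\le\sigma\le1).
\end{equation}

Let $u$ be the number of $i\in O$ with $m_i>2$. We may assume that $u\ge1$. From the definition of $\mu$, only triangle groups have $\mu<\frac16$. Those with $\mu<\frac1{15}$ are $(2,3,7)$, $(2,3,8)$, $(2,4,5)$ and $(2,3,9)$, of measures $\frac1{42},\frac1{24},\frac1{20},\frac1{18}$. The first is perfect, so it does not occur here.

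Suppose that $t=2$. Give each of the $u$ periods weight $0.047$ if it is 4, and weight $0.036$ otherwise. We need the total weight to be less than $\mu$.
\begin{itemize}
\item If $u=1$, this holds because $0.036<\frac1{24}$ and $0.047<\frac1{20}$.
\item If $u=2$, then either $\mu\ge\frac16>0.094$, or $\G$ is a triangle group $(2,4,2l)$ with $l\ge3$. In the latter case $\mu\ge\frac1{12}>0.083$.
\item If $u\ge3$, then $\mu\ge\frac{3u}4-2\ge\frac u{12}>0.047u$.
\end{itemize}

Suppose that $t\ge3$. The left side of \eqref{need} is at most $u/16$, and the right side is at least $2\mu$.
\begin{itemize}
\item If $u=1$, then $2\mu\ge\frac1{12}$.
\item If $u=2$, then $2\mu\ge\frac2{15}>\frac18$ unless $\G=(2,3,9)$. For that group, $L_3+L_9\le\frac1{16}+\frac1{24}<\frac19=2\mu$.
\item If $u\ge3$, then $\mu\ge\max(\frac16,\frac{2u}3-2)\ge\frac u{18}$, the triangle group of least measure in this case being $(3,3,6)$.
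\end{itemize}
This proves \eqref{need}.
\end{proof}

\subsection{Proof of Theorem \ref{gen}}

(i) Take $\delta$ from Proposition \ref{index} for $\e/2$. By \cite[Theorem 6.3]{GLT1}, the number of conjugacy classes of maximal subgroups of $G$ is $O(n^6\log q)$, which is $q^{o(n)}$. Also $q^{n/3}\le\ell(G)\le q^{2n}$. We may assume that $\e<\mu$. Then the image of a random homomorphism lies in a proper subgroup of index at most $q^{\delta n^2}$ with probability at most $\frac12\ell(G)^{-\mu+\e}$.

It suffices to show that the remaining non-surjective homomorphisms have probability at most $q^{-c'n^2}$, for some $c'>0$. Passing to a quotient by a normal subgroup $K$ loses at most a factor $|K|^{d+e}$ in the number of homomorphisms, so we may ignore normal subgroups of order $\approx1$.

Suppose first that the image fixes a proper nonzero totally singular subspace, and choose a minimal one. The image is irreducible on it, and its stabilizer $P$ has index greater than $q^{\delta n^2}$. There are $O(n)$ orbits of such subspaces. By Proposition \ref{parab} and \eqref{size}, each contributes a probability $\lesssim|G:P|^{-\mu}<q^{-\mu\delta n^2}$.

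Otherwise the image lies in a non-parabolic maximal subgroup $M$ of index greater than $q^{\delta n^2}$. We bound $\pi(M)$ using Aschbacher's theorem \cite{As} and the description of the classes $\CC_1,\dots,\CC_8$ in \cite[Chapter 4]{KL}. The condition on the index excludes stabilizers of nonsingular 1-spaces, and orthogonal subgroups of symplectic groups.

If $|M|\lesssim|G|^{\mu/2(d+e)}$, then the trivial bound $|\Hom(\G,M)|\le|M|^{d+e}$ gives $\pi(M)\lesssim|G|^{-\mu/2}$. This covers $\CC_6$ and $\CC_7$. It also covers the almost simple class, whose members have order at most $\max(q^{6n},(n+2)!)$ modulo scalars \cite{Li}. A member of $\CC_2$, $\CC_3$ or $\CC_5$ has order $\approx|G|^{1/t}$, where $t$ is the number of summands or the degree of the field extension. So in these classes we may assume that $t$ is bounded in terms of $\G$.

Modulo a normal subgroup of order $\approx1$, each remaining $M$ embeds in a group $A$ with $|A|\approx|M|$, of one of the following types.
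\begin{itemize}
\item[(a)] $A=\Delta$ or $\Delta_1\times\Delta_2$. This covers stabilizers of nondegenerate subspaces (including the members of $\CC_2$ with two non-isometric summands), and the classes $\CC_4$, $\CC_5$ and $\CC_8$.
\item[(b)] $A=\Delta.t$, of kind (F) or (G), with $|A|^t\approx|G|$. This covers $\CC_3$ and, when there is a form, the stabilizers of pairs of complementary totally singular subspaces. Kind (G) arises for $GL_{n/2}(q).2$ and $GU_{n/2}(q).2$ in symplectic and orthogonal groups, and kind (F) in all other cases. If $M$ induces no outer element, it falls under (a).
\item[(c)] $A=\Delta\wr S_t$. This covers the rest of $\CC_2$.
\end{itemize}

In type (b), Proposition \ref{twist} and \eqref{size} give $\pi(M)\lesssim|A|^{t\mu-c}|G|^{-\mu}\approx|G|^{-c/t}$.

In type (a), Proposition \ref{inner} gives $|\Hom(\G,A)|\lesssim|A|^{1+\mu}$. The same bound holds in type (c). Indeed, fix one of the boundedly many actions of $\G$ on $t$ points, with orbits of lengths $t_j$ and point stabilizers $\G_j$. Each $\G_j$ is a Fuchsian group of measure $t_j\mu$. The number of lifts of the action to $A$ is
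\[
\prod_j|\Delta|^{t_j-1}|\Hom(\G_j,\Delta)|\lesssim|\Delta|^{t+t\mu}.
\]
So in types (a) and (c) we have $\pi(M)\lesssim|G:M|^{-\mu}<q^{-\mu\delta n^2}$. Summing over the $q^{o(n)}$ classes of maximal subgroups completes the proof of (i).

\medskip
(ii) Let $G=SL_n(q)$, and let $M$ be the stabilizer of a nonzero vector. Let $Z$ be the number of nonzero vectors fixed by the image of a random homomorphism, so that $\mathbb E(Z)=\pi(M)$.

By \eqref{jm}, at least half of the solutions of $x^m=1$ in $G$ satisfy $\dim\ker(x-1)\ge r(x)\ge n/m-o(n)$. Hence $|G:M|\,j_m(M)\ge j_m(G)\,q^{n/m-o(n)}$. It follows that the trivial character of $M$ contributes at least $q^{-\mu n-o(n)}$ to $\pi(M)$. Every other irreducible character of $M$ has degree at least $q^{n/3}$. By \eqref{tail}, these characters contribute at most $q^{-4\mu n/3+o(n)}$ in modulus. So $\mathbb E(Z)\ge q^{-\mu n-o(n)}$.

The group $G$ has $q$ orbits on pairs of nonzero vectors, each of length between $q^n-1$ and $q^{2n}$. By Proposition \ref{index}, $\mathbb E(Z^2)\le q^{-\mu n+o(n)}$. Therefore
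\[
1-P_\G(G)\ge\mathbb P(Z>0)\ge\mathbb E(Z)^2/\mathbb E(Z^2)\ge q^{-\mu n-o(n)}.
\]
Since $\ell(G)=(q^n-1)/(q-1)$, this proves (ii). \qed

\subsection{Deduction of Corollary \ref{quot}}

An epimorphism $\G\to G$ has torsion-free kernel if each $x_i$ maps to an element of order exactly $m_i$. Otherwise it factors through one of finitely many groups $\G'$, obtained by replacing a period by a proper divisor, and $\mu(\G')<\mu$.

If $\mu(\G')\le0$, then $\G'$ is soluble or isomorphic to $A_5$, so it does not map onto $G$. If $\mu(\G')>0$, then \eqref{size} shows that $|\Hom(\G',G)|/|\Hom(\G,G)|\to0$ as $n\to\infty$, uniformly in $q$. By Theorem \ref{gen}, for large $n$ most homomorphisms $\G\to G$ are therefore surjective with torsion-free kernel. \qed

\begin{thebibliography}{99}

\bibitem{As} M. Aschbacher, On the maximal subgroups of the finite classical groups, \emph{Invent. Math.} {\bf 76} (1984), 469--514.

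\bibitem{BLST} R. Bezrukavnikov, M. W. Liebeck, A. Shalev and P. H. Tiep, Character bounds for finite groups of Lie type, \emph{Acta Math.} {\bf 221} (2018), 1--57.

\bibitem{Ca} R. W. Carter, \emph{Finite Groups of Lie Type: Conjugacy Classes and Complex Characters}, Wiley, 1985.

\bibitem{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} {\bf 103} (1976), 103--161.

\bibitem{Ev} B. Everitt, Alternating quotients of Fuchsian groups, \emph{J. Algebra} {\bf 223} (2000), 457--476.

\bibitem{FL} S. Fomin and N. Lulov, On the number of rim hook tableaux, \emph{J. Math. Sci.} {\bf 87} (1997), 4118--4123.

\bibitem{G1} M. Geck, A first guide to the character theory of finite groups of Lie type, arXiv:1705.05083.

\bibitem{G2} M. Geck, Computing Green functions in small characteristic, arXiv:1904.06970.

\bibitem{GM} M. Geck and G. Malle, \emph{The Character Theory of Finite Groups of Lie Type: A Guided Tour}, Cambridge Univ. Press, 2020.

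\bibitem{GLT1} R. M. Guralnick, M. Larsen and P. H. Tiep, Representation growth in positive characteristic and conjugacy classes of maximal subgroups, \emph{Duke Math. J.} {\bf 161} (2012), 107--137; arXiv:1009.2437.

\bibitem{GLT2} R. M. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds for finite classical groups, \emph{Invent. Math.} {\bf 235} (2024), 151--210; numbering as in arXiv:1904.08070.

\bibitem{KL} P. B. Kleidman and M. W. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge Univ. Press, 1990.

\bibitem{LaS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} {\bf 32} (1974), 418--443.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} {\bf 76} (1954), 819--827.

\bibitem{LL} M. Larsen and A. Lubotzky, Representation varieties of Fuchsian groups, arXiv:1203.3408.

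\bibitem{LTT} M. Larsen, J. Taylor and P. H. Tiep, Representation growth of Fuchsian groups and modular forms, arXiv:2407.07193.

\bibitem{Li} M. W. Liebeck, On the orders of maximal subgroups of the finite classical groups, \emph{Proc. London Math. Soc.} {\bf 50} (1985), 426--446.

\bibitem{LP} M. W. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, \emph{J. Algebra} {\bf 198} (1997), 538--562.

\bibitem{LSe} M. W. Liebeck and G. M. Seitz, \emph{Unipotent and Nilpotent Classes in Simple Algebraic Groups and Lie Algebras}, Amer. Math. Soc., 2012.

\bibitem{LS1} M. W. Liebeck and A. Shalev, Fuchsian groups, finite simple groups and representation varieties, \emph{Invent. Math.} {\bf 159} (2005), 317--367.

\bibitem{LS2} M. W. Liebeck and A. Shalev, Character degrees and random walks in finite groups of Lie type, \emph{Proc. London Math. Soc.} {\bf 90} (2005), 61--86.

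\bibitem{LST} M. W. Liebeck, A. Shalev and P. H. Tiep, Character ratios, representation varieties and random generation of finite groups of Lie type, \emph{Adv. Math.} {\bf 374} (2020), 107386.

\bibitem{LT} A. Lucchini and M. C. Tamburini, Classical groups of large rank as Hurwitz groups, \emph{J. Algebra} {\bf 219} (1999), 531--546.

\bibitem{LTW} A. Lucchini, M. C. Tamburini and J. S. Wilson, Hurwitz groups of large rank, \emph{J. London Math. Soc.} {\bf 61} (2000), 81--92.

\bibitem{Lu1} G. Lusztig, \emph{Characters of Reductive Groups over a Finite Field}, Ann. of Math. Studies 107, Princeton Univ. Press, 1984.

\bibitem{Lu2} G. Lusztig, Character sheaves V, \emph{Adv. Math.} {\bf 61} (1986), 103--155.

\bibitem{Sh} T. Shoji, Character sheaves and almost characters of reductive groups I, II, \emph{Adv. Math.} {\bf 111} (1995), 244--313, 314--354.

\bibitem{We} A. Weil, Remarks on the cohomology of groups, \emph{Ann. of Math.} {\bf 80} (1964), 149--157.

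\end{thebibliography}

\end{document}
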